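\documentclass[10pt,fleqn]{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\sP}{\sharp\mathbf{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cut}{\operatorname{cut}}

\begin{document}
\title{The Tutte and Edge Elimination Polynomials\\ are Hard on Almost All Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Tutte polynomial, and with it the edge elimination polynomial
$\xi(G,x,y,z)$ of I. Averbouch, B. Godlin and J.A. Makowsky (2007), is
$\sP$-hard in the worst case. We show that both remain $\sP$-hard on a
uniformly random graph: if a randomized polynomial time algorithm computes
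one of them on any inverse polynomial fraction of all graphs, then
$\mathbf{P}^{\sP}=\mathbf{BPP}$. We then treat single evaluations. Unless
$\mathbf{NP}=\mathbf{RP}$, there is no such algorithm for $T(G,a,b)$ at any
integer point with $|b|\ge2$ other than $(2,2)$. This covers the numbers of
connected spanning subgraphs, of strong orientations and of nowhere-zero
flows. The same holds for $\xi$ at almost all integer points. The reduction
hides an arbitrary instance among the vertices of smallest degree, and
recovers the answer by interpolating in these degrees.
\end{abstract}

\section{Introduction}
The classical graph polynomials are hard to compute. F. Jaeger, D. Vertigan
and D. Welsh \cite{JVW} showed that the Tutte polynomial is $\sP$-hard at
all points outside one curve and a finite set. Averbouch, Godlin and Makowsky
\cite{AGM} introduced a common generalization $\xi$ of the Tutte, matching
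and bivariate chromatic polynomials and asked where it is easy, and
C. Hoffmann \cite{Hof} proved that it is hard at most points. These theorems
concern almost all \emph{points}, but their proofs use very special
\emph{graphs}, built from gadgets. They leave open the possibility that the
polynomials are easy for almost all graphs. We exclude this possibility.

Graphs in this paper are simple, with vertex set $V=\{1,\dots,n\}$. A
\emph{random graph} is chosen uniformly among them. For $S\subseteq V$ we
write $d(S)$ for the sum of the degrees $d(v)$, $v\in S$, and $e(S)$ for the
number of edges of the induced subgraph $G[S]$. The number of edges leaving
$S$ is $\cut(S)=d(S)-2e(S)$.

\subsection{The polynomials}
For $A\subseteq E$, let $\iota(A)$ be the number of isolated vertices of
$(V,A)$ and let $\kappa(A)$ be the number of its other components.

\paragraph{Edge elimination polynomial.}
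Collecting terms in the subset expansion of \cite[Theorem 2]{AGM} gives
(cf.\ M. Trinks \cite{Tri})
\begin{equation}\label{xi}
\xi(G,x,y,z)=\sum_{A\subseteq E}y^{|A|}\,x^{\iota(A)}\,(x+z/y)^{\kappa(A)} .
\end{equation}

\paragraph{Tutte polynomial.}
The Potts form of the Tutte polynomial is $Z(G,q,y)=\xi(G,q,y,0)$. For
connected $G$ we have the polynomial identity
\begin{equation}\label{tutte}
q^{-1}Z(G,q,b-1)=(b-1)^{n-1}\,T(G,a,b),\qquad q=(a-1)(b-1).
\end{equation}

\paragraph{Ising polynomial.}
This is the univariate instance
\[
I(G,t)=\sum_{S\subseteq V}t^{\cut(S)}=t^{|E|}\,Z(G,2,t^{-1}-1).
\]

\subsection{Hardness on almost all graphs}
\begin{defn}
A function $f$ on graphs is \emph{weakly computable} if there are a
randomized polynomial time algorithm and a constant $c$ with the following
property. For every large $N$ there is an $n\in[N,N^c]$ such that, on a
random graph $G$ with $n$ vertices, the algorithm outputs $f(G)$ with
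probability at least $n^{-c}$. We call such an $n$ \emph{successful}.
\end{defn}

Thus the algorithm may be wrong on almost all graphs, and it need not know
when it is right. Our main result is:

\begin{thm}\label{thm_poly}
If one of the polynomials $I(G,t)$, $T(G,a,b)$, $\xi(G,x,y,z)$ is weakly
computable, then $\mathbf{P}^{\sP}=\mathbf{BPP}$.
\end{thm}

\subsection{Single evaluation points}
In the worst case one passes from a polynomial to its values by thickening
and stretching edges. Applied to a random graph, these operations do not
give a random graph. Nevertheless, single values are hard as well.

\begin{thm}\label{thm_tutte}
Let $a,b$ be integers with $|b|\ge2$ and $(a,b)\ne(2,2)$. If the number
$T(G,a,b)$ is weakly computable, then $\mathbf{NP}=\mathbf{RP}$.
\end{thm}

The points $(1,2)$, $(0,2)$ and $(0,1-r)$ give:

\begin{cor}
Unless $\mathbf{NP}=\mathbf{RP}$, none of the following is weakly
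computable: the number of connected spanning subgraphs, the number of
strongly connected orientations, and the number of nowhere-zero
$\mathbb{Z}_r$-flows for a fixed $r\ge3$.
\end{cor}

\begin{thm}\label{thm_xi}
Let $x,y,z$ be rational, with $y\notin\{0,-1,-2\}$ and $q=x+z/y\ne0$.
Suppose that some odd prime $p$, dividing none of the denominators of
$x,y,z$, satisfies one of the conditions
\begin{itemize}
\item[(a)] $1+y\equiv-1$ and $z\not\equiv0 \pmod p$;
\item[(b)] $(1+y)^2\equiv-1$ and $z\equiv0\pmod p$, and $q\neq1$.
\end{itemize}
If the number $\xi(G,x,y,z)$ is weakly computable, then
$\mathbf{NP}=\mathbf{RP}$.
\end{thm}

\begin{rem}
Condition (a) holds for a set of integer points of density one. Some
exceptions are unavoidable. We have $T(G,2,2)=2^{|E|}$. The value $T(G,-2,0)$
counts proper $3$-colorings up to a simple factor, so it is $\sP$-hard, but
it vanishes on almost all graphs. Hence the dichotomy of \cite{JVW} does not
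carry over unchanged.
\end{rem}

\subsection{Comparison with earlier work}
Reductions from the worst case to the average case by interpolation go back
to R. Lipton \cite{Lip}. They were extended to inverse polynomial success
probability for the permanent by J.-Y. Cai, A. Pavan and D. Sivakumar
\cite{CPS}. The closest result for a partition function is due to
D. Gamarnik and E. K{\i}z{\i}lda\u{g} \cite{GK}, who treat the Ising model
with Gaussian couplings and fields. These arguments need random weights
taking many values, whereas a random graph has one bit for each pair of
vertices.

For unweighted graphs, O. Goldreich and G. Rothblum \cite{GR} reduce
counting $k$-cliques to a specially constructed distribution.
E. Boix-Adser\`a, M. Brennan and G. Bresler \cite{BBB} reach the uniform
distribution, with $(\log n)^{O(k^2)}$ queries to an algorithm which is
almost always right. These are results about the exponent of a polynomial
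running time. The complexity of graph polynomials on random graphs is
discussed by K. Markstr\"om \cite[Section 7]{Mar}. We know of no earlier
proof that a classical graph polynomial is $\sP$-hard or $\mathbf{NP}$-hard
under the uniform distribution. Exactness is essential here: for $a\ge1$ and
$b>1$, N. Alon, A. Frieze and D. Welsh \cite{AFW} approximate $T(G,a,b)$ in
polynomial time on all graphs of linear minimum degree.

Several ideas are borrowed. The vertices of extreme degree were used to label
random graphs in \cite{BES}. Interpolation through statistically invisible
perturbations appears in \cite{AA}. Lemma \ref{lem_hide} is a planted form of
the fact that random graphs contain all small graphs as vertex-minors
\cite{Cau,Asc}, and we prove it by the collision argument of the leftover
hash lemma \cite{ILL}. Lemma \ref{lem_decode} is a version of the direct
product decoder of R. Impagliazzo, R. Jaiswal, V. Kabanets and A. Wigderson
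\cite{IJKW}.

\medskip
Sections \ref{sec_random}--\ref{sec_decode} prepare the tools, and Section
\ref{sec_red} contains the reduction. We deduce Theorem \ref{thm_poly} in
Section \ref{sec_poly}, and Theorems \ref{thm_tutte} and \ref{thm_xi} in
Section \ref{sec_points}. Open questions follow in Section \ref{sec_open}.

\section{Properties of random graphs}\label{sec_random}
From now on $n$ is large, and we use the parameters
\begin{gather*}
k=\lfloor n^{0.001}\rfloor,\qquad m=\lfloor n^{0.05}\rfloor,\qquad
K=\lfloor n^{0.07}\rfloor,\qquad \zeta=\lfloor n^{0.15}\rfloor,\\
L=\lfloor n^{0.445}\rfloor,\qquad \Gamma=\lfloor n^{0.45}\rfloor,\qquad
\tau=\lfloor n/2-\sqrt{0.47\,n\ln n}\rfloor .
\end{gather*}
A graph is \emph{typical} if
\begin{itemize}
\item[(T1)] all degrees are within $n^{0.51}$ of $n/2$;
\item[(T2)] $\cut(S)\ge n^2/20$ whenever $n/4\le|S|\le3n/4$;
\item[(T3)] at most $K$ vertices have degree at most $\tau+7\sqrt n$;
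\item[(T4)] every interval of length $L/2$ in $[\tau,\tau+7\sqrt n]$
contains the degrees of at least $k$ vertices.
\end{itemize}
By (T1) and (T2), typical graphs are connected.

\begin{lem}\label{lem_typ}
A random graph is typical with probability $1-\exp(-n^{\Omega(1)})$.
\end{lem}
\begin{proof}
(T1) and (T2) follow from Hoeffding's inequality and a union bound.

For (T3), fix $K$ vertices. Their numbers of neighbors among the other
vertices are independent, and each is at most $\tau+7\sqrt n$ with
probability at most $n^{-0.94+o(1)}$. So (T3) fails with probability at most
$(n^{0.06+o(1)}/K)^K$.

For (T4), fix a set $A$ of $\lfloor n^{0.998}\rfloor$ vertices and expose
$G[A]$. With probability $1-\exp(-n^{\Omega(1)})$ all its degrees are within
$\sqrt n$ of $|A|/2$. The degrees in $G$ of the vertices of $A$ are now
independent. By Stirling's formula, each takes any given integer value in
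$[\tau,\tau+7\sqrt n]$ with probability $n^{-1.44+o(1)}$. So an interval of
length $L/2$ contains $n^{0.003+o(1)}$ of them in expectation. Apply
Chernoff's bound and a union bound over the intervals.
\end{proof}

We shall overwrite parts of a random graph which are selected by looking at
the graph. Let $W$ be a rule which assigns to some graphs $G$ a set $W(G)$ of
$s$ vertices. Call $G$ \emph{stable} if $W(G)$ is defined and $W(G')=W(G)$
for all $G'$ which differ from $G$ only inside $W(G)$.

\begin{lem}\label{lem_replace}
Let $G$ and $H$ be independent random graphs with $n$ and $s$ vertices.
If $W(G)$ is defined, replace $G[W(G)]$ by $H$, preserving the order of the
vertices. For every stable $G'$, the probability that the result is $G'$ and
$W(G)=W(G')$ equals $2^{-\binom n2}$.
\end{lem}
\begin{proof}
This happens exactly when $H=G'[W(G')]$ and $G$ agrees with $G'$ on all
pairs not contained in $W(G')$.
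\end{proof}

\section{Hiding a counting problem in a random graph}\label{sec_hide}
Let $\varphi$ be a polynomial of degree at most two in $r$ variables, with
integer coefficients. Its \emph{size} $|\varphi|$ is $r$ plus the sum of the
absolute values of the coefficients. Our worst case problem is to compute
\[
N_\varphi(X)=\sum_{u\in\{0,1\}^r}X^{2\varphi(u)} .
\]
On Boolean arguments, $uv-2(u+v)g+3g$ and $(u+g-1)^2$ are nonnegative. They
vanish exactly when $g=u\wedge v$ and $g=\neg u$, respectively. Sum these over
the gates of a Boolean circuit, and add $1-g$ for the output gate $g$. This
gives a $\varphi\ge0$ of linear size whose zeros are the satisfying
assignments, extended by the values of the gates.

\begin{lem}\label{lem_hide}
Given $\varphi$ and a large $k\ge|\varphi|^3$, one can sample in time
polynomial in $k$ a graph $H$ with $k$ vertices, a set $W'\subseteq V(H)$,
numbers $\chi_v\in\{\pm1\}$ and $t_v\in\{0,1\}$ for $v\in W'$, and integers
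$\alpha,\gamma$, such that
\begin{equation}\label{hide}
\sum_{T\subseteq W'}(-1)^{e(T)}\prod_{v\in T}\chi_vX^{t_v}
=\pm2^{\alpha}X^{\gamma}N_\varphi(X).
\end{equation}
The distribution of $H$ is within total variation distance $2^{-\Omega(k)}$
of the uniform one.
\end{lem}
\begin{proof}
Using $2uv=u+v-(u\oplus v)$ and $-u=(1\oplus u)-1$, write
$2\varphi+\gamma=\sum_{i=1}^t\psi_i$, where $t=O(|\varphi|)$ and each
$\psi_i:\{0,1\}^r\to\{0,1\}$ is affine over $\F_2$. Then
\[
\sum_{u\in\F_2^r}\ \sum_{u',u''\in\F_2^t}
(-1)^{\sum_iu_i''(u_i'+\psi_i(u))}X^{|u'|}=2^tX^\gamma N_\varphi(X),
\]
where $|u'|$ is the number of ones in $u'$. Let $D$ be the set of these
$r+2t$ variables, and let $Q$ be the quadratic function on $\F_2^D$ in the
exponent. Put $t_v=1$ for the variables $u_i'$, and $t_v=0$ otherwise.

The graph $H$ has vertex set $D\cup P$, where $|P|=k-|D|\ge k/2$. Choose the
edges meeting $P$ uniformly, and let $B$ be the $D\times P$ adjacency matrix
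over $\F_2$. Choose $R\subseteq P$ uniformly. Let $A\subseteq R$ index the
lexicographically first row basis of the adjacency matrix of $H[R]$. As that
matrix is symmetric, the adjacency matrix of $H[A]$ is invertible. Let $N_R$
be its inverse, padded with zeros to a $P\times P$ matrix.

We identify sets with vectors. For $a\in\F_2^D$ put
$a^*=N_RB^{\top}a\in\F_2^A$. For $b\in\F_2^A$ we have, modulo $2$,
\[
e(a\cup b)=e(a)+a^{\top}Bb+e(b)=e(a)+e(a^*)+e(b+a^*).
\]
The quadratic form $e$ is nondegenerate on $\F_2^A$, so
$\sum_b(-1)^{e(b)}=\pm2^{|A|/2}$. The bilinear form associated with
$a\mapsto e(a^*)$ has matrix $BN_RB^{\top}$. Let the adjacency matrix of $H[D]$
be the sum of $BN_RB^{\top}$ and the matrix of the bilinear form of $Q$. Then
$e(a)+e(a^*)+Q(a)$ is linear in $a$, and we choose the signs $\chi_v$,
$v\in D$, to cancel it. With $W'=D\cup A$ and $\chi_v=1$ on $A$ we obtain
(\ref{hide}).

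It remains to examine the distribution. Let $R'$ be an independent copy of
$R$, and put $N=N_R+N_{R'}$. The rows of $N$ indexed by $A\setminus R'$ are
independent. Therefore
\[
\operatorname{rank}N\ge|R\setminus R'|-|R\setminus A| .
\]
The kernel of the adjacency matrix of $H[R]$ has size $2^{|R\setminus A|}$.
Its expected size is at most $3$, since it contains a given nonzero vector
with probability $2^{1-|R|}$. Hence $\operatorname{rank}N\ge|P|/16$, except
with probability $2^{-\Omega(k)}$.

The matrix $B$ is independent of $N$. Denote its rows by $B_i$. A nonempty sum
of entries of $BNB^{\top}$ above the diagonal contains some term
$B_iNB_j^{\top}$, and no other term involves both rows. Averaging first over
$B_i$ and then over $B_j$ shows that its bias is at most
$2^{-\operatorname{rank}N}$. With $\nu=\binom{|D|}2$, Fourier inversion gives
\[
\Pr[BN_RB^{\top}=BN_{R'}B^{\top}]\le2^{-\nu}+2^{-\Omega(k)} .
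\]
The left side is the expected collision probability of $H[D]$, given the edges
meeting $P$. By the Cauchy--Schwarz inequality, the distance of $H$ from the
uniform distribution is at most $(2^{\nu}2^{-\Omega(k)})^{1/2}$. Finally,
$\nu=O(k^{2/3})$.
\end{proof}

\section{Correcting an algorithm which is rarely right}\label{sec_decode}
\begin{lem}\label{lem_decode}
Let $u=(u_1,\dots,u_m)$ have independent, efficiently samplable coordinates,
and let $f_1,\dots,f_m$ be functions. Suppose that a randomized polynomial time
algorithm $\mathcal O$ outputs $(f_1(u_1),\dots,f_m(u_m))$ on input $u$ with
probability at least $\varepsilon$, where $\varepsilon\ge m^{-O(1)}$ and $m$ is
large. Then one can construct, at random and in polynomial time, randomized
polynomial time procedures $\mathcal O_1,\dots,\mathcal O_m$ with the following
property. With probability at least $\varepsilon/4$, at least $m/4$ indices $j$
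satisfy
\begin{equation}\label{accurate}
\Pr[\mathcal O_j(u_j)\ne f_j(u_j)]=O\big(\sqrt{(\log m)/m}\big),
\end{equation}
where $u_j$ is a fresh sample.
\end{lem}
\begin{proof}
Sample $u$, run $\mathcal O$ on it, and store the answer. Choose
$J\subseteq\{1,\dots,m\}$ uniformly. A \emph{trial} is a run of $\mathcal O$ on
a vector which agrees with $u$ on $J$ and is sampled afresh elsewhere. For
$j\notin J$, the procedure $\mathcal O_j$ makes up to
$\lceil4m^2/\varepsilon\rceil$ trials with its input placed in coordinate $j$.
It returns entry $j$ of the first answer which agrees with the stored one on
$J$. For $j\in J$ the procedure is arbitrary.

Let $\mathcal A$ be the event that a trial is right on $J$. Let $\mathcal B$ be
the event that it is right on $J$ and wrong in more than
$r=\lceil\log_2(4m/\varepsilon^2)\rceil$ coordinates. Let $\alpha$ and $\beta$
be their probabilities given $J$ and $u_J$. Each of the following events has
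probability at most $\varepsilon/4$:
\begin{itemize}
\item the stored answer is right, but $\alpha<\varepsilon/4$;
\item $\beta>\varepsilon/m$ (because $\mathbb E\beta\le2^{-r}$);
\item $|J|>2m/3$.
\end{itemize}
So with probability at least $\varepsilon/4$ the stored answer is right and
none of them occurs. Assume this.

Given $\mathcal A$, a trial has at most $r+4$ wrong coordinates in expectation.
Let $\mu_j$ be the law of $u_j$, and let $\nu_j$ be the law of coordinate $j$ of
a trial given $\mathcal A$. By independence, the relative entropies satisfy
$\sum_{j\notin J}D(\nu_j\|\mu_j)\le\ln(1/\alpha)$. Hence, for at least $m/4$
indices $j\notin J$, both $D(\nu_j\|\mu_j)$ and
$\Pr[\text{wrong at }j\mid\mathcal A]$ are $O((\log m)/m)$.

For such a $j$, give $\mathcal O_j$ an input with law $\nu_j$. If the number of
trials were unlimited, the accepted one would be distributed as a trial
conditioned on $\mathcal A$. The inputs whose acceptance probability is below
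$\alpha/m$ have $\nu_j$-measure at most $1/m$. For the other inputs, all
trials are rejected with probability at most $e^{-m}$. So the error is
$O((\log m)/m)$ under $\nu_j$, and Pinsker's inequality gives (\ref{accurate}).
\end{proof}

\section{The reduction}\label{sec_red}
All our theorems come from sums over small sets of vertices, of the form
\begin{equation}\label{sigma}
\sigma_s(G)=\sum_{|S|=s}\lambda^{d(S)}\,\omega(G[S]),\qquad 0\le s\le K .
\end{equation}

\begin{prop}\label{prop_main}
Fix a prime $\ell$. Let a reduced fraction $\lambda=\lambda_1/\lambda_2$ and an
odd integer $M\geq3$ be computable in time polynomial in $n$. Let $\omega$ be an
integer-valued graph invariant, which may also depend on $n$. Suppose that, for
large $n$,
\begin{itemize}
\item[(i)] $\ell$ divides $\lambda_1$, and $|\lambda_1|,|\lambda_2|\le2^k$;
\item[(ii)] $\lambda\equiv-1$ or $\lambda^2\equiv-1\pmod M$;
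\item[(iii)] $|\omega(H)|\le2^{k|V(H)|^2}$ and
$\omega(H)\equiv(-1)^{|E(H)|}\pmod M$ for all $H$.
\end{itemize}
If $(\sigma_0,\dots,\sigma_K)$ is weakly computable, then there is a randomized
polynomial time algorithm which, on every input $\varphi$, chooses an $n$ with
$k\ge|\varphi|^3$ and outputs $N_\varphi$ modulo $M$ with probability at least
$1/\mathrm{poly}(|\varphi|)$.
\end{prop}

We first describe the idea. Modulo a high power of $\lambda$, the sum $\sigma_s$
sees only sets which consist of nearly the $s$ smallest degrees. So one graph
carries many independent local problems, and Lemma \ref{lem_decode} applies.
In one of them we hide $\varphi$. Raising the degree of a vertex multiplies its
weight in (\ref{sigma}) by a power of $\lambda$, and small changes of this kind
are statistically invisible. They supply a new variable, by which we separate
the hidden instance from its surroundings.

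\begin{proof}
The algorithm guesses a large successful $n$ with $k\ge|\varphi|^3$, from a
range of polynomial size. Assume that the guess is right, and put
$\varepsilon=n^{-c}$. Two rationals are called \emph{congruent modulo
$\lambda^t$} if their difference, divided by $\lambda^t$, has denominator prime
to $\ell$.

\paragraph{Step 1: Frames.}
Independently of the random graph $G$, choose uniformly a set $U$ of $\zeta$
vertices and an integer $0\le\theta<\Gamma$. For $v\notin U$ let $d^-(v)$ be its
degree in $G-U$. For $1\le j\le m$ put
\begin{gather*}
\tau_j=\tau+\theta+4j\Gamma,\\
B_j=\{v\notin U:|d^-(v)-\tau_j|<2\Gamma\},\qquad
C_j=\{v\notin U:d^-(v)<\tau_j\}.
\end{gather*}
The sets $B_j$ are disjoint. All $B_j$ and $C_j$ are contained in
\[
\Lambda=\{v\notin U:d^-(v)\le\tau+6\sqrt n\}.
\]
Let $u_j$ be the set of edges between $U$ and $B_j$. The \emph{frame} consists
of $U$, $\theta$ and the rest of $G$. Given the frame, $u_1,\dots,u_m$ are
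independent and uniform. The frame is \emph{good} if
\begin{itemize}
\item[(F1)] $|\Lambda|\le K$;
\item[(F2)] each vertex of $U$ has at least $\tau+6\sqrt n$ neighbors outside
$\Lambda$;
\item[(F3)] for each $j$, at least $k$ vertices have
$d^-(v)\in[\tau_j,\tau_j+L]$, and no $d^-(v)$ is within $k$ of an end of this
interval.
\end{itemize}
Fix a typical $G$. Then (F1) follows from (T3). With probability at least
$1-K\zeta/n$, the set $U$ avoids the vertices counted in (T3). This gives (F2)
and, with (T4), the first part of (F3). The second part excludes only $O(Kk)$
values of $\theta$. So for every typical $G$ the frame is good with
probability $1-o(1)$.

By Lemma \ref{lem_typ}, with probability at least $\varepsilon/2$ the frame is
good and the given algorithm is right on $G$. Call a good frame \emph{useful}
if the conditional probability of a right answer is at least $\varepsilon/4$.
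Then the frame is useful with probability at least $\varepsilon/4$.

\paragraph{Step 2: Local sums.}
Fix a good frame. Put
\[
g_j(S)=\sum_{v\in S\setminus C_j}(d(v)-\tau_j)
+\sum_{v\in C_j\setminus S}(\tau_j-d(v)).
\]
Call $S$ \emph{$j$-local} if $S\triangle C_j\subseteq B_j$, and define
\[
\Phi_{j,s}=\sum_{S\ j\text{-local},\ |S|=s}\lambda^{g_j(S)}\,\omega(G[S]).
\]
A local set avoids $U$, so $G[S]$ is determined by the frame. Its exponent
involves only degrees in $B_j$. Hence $\Phi_{j,s}$ is a function of $u_j$ alone.

The terms of the first sum in $g_j(S)$ are nonnegative, and they are at least
$2\Gamma$ for $v\notin B_j$; for $v\in U$ this uses (F2). The second sum has at
most $K$ terms. They are at least $-\zeta$, and at least $2\Gamma-\zeta$ for
$v\notin B_j$. So $g_j(S)\ge2\Gamma-K\zeta\ge\Gamma$ if $S$ is not $j$-local,
and consequently
\begin{equation}\label{local}
\Phi_{j,s}\equiv\lambda^{-d(C_j)-\tau_j(s-|C_j|)}\,\sigma_s(G)
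\pmod{\lambda^\Gamma}.
\end{equation}
Let $f_j(u_j)$ be the list of the classes of $\Phi_{j,0},\dots,\Phi_{j,K}$
modulo $\lambda^\Gamma$. By (\ref{local}), one right answer for $G$ yields all
the $f_j(u_j)$ at once. On a useful frame we may therefore apply Lemma
\ref{lem_decode}, with $\varepsilon/4$ in place of $\varepsilon$.

\paragraph{Step 3: Planting.}
The algorithm samples $G$, $U$, $\theta$ and a uniform index $j$. Let $W$
consist of the first $k$ vertices, by label, with
$d^-(v)\in[\tau_j,\tau_j+L]$. The algorithm replaces $G[W]$ by the graph $H$ of
Lemma \ref{lem_hide}, so that $W'\subseteq W$. It then constructs
$\mathcal O_j$ for the resulting frame.

Put $\rho=\lceil10K/m\rceil$. In a good frame, at most $m/10$ of the sets $B_j$
have more than $\rho$ elements. By (F3), a graph with a good frame is stable for
our rule. So Lemmas \ref{lem_replace}, \ref{lem_hide} and \ref{lem_decode} show
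that, with probability at least
\[
\frac\varepsilon4\cdot\frac\varepsilon{16}\cdot\Big(\frac14-\frac1{10}\Big)
-2^{-\Omega(k)}=\Omega(\varepsilon^2),
\]
the resulting frame is useful, the rule still selects $W$, we have
$|B_j|\le\rho$, and $\mathcal O_j$ satisfies (\ref{accurate}). We assume all
this, and write $C=C_j$ and $g=g_j$. Note that $W\subseteq B_j\setminus C$.

\paragraph{Step 4: Raising the degrees.}
Sample a fresh $u_j$. From now on $d(v)$ and $g$ refer to this sample. By (ii),
$\lambda^4\equiv1$ modulo $M$, and $-1$ is a power of $\lambda$. So for each
$v\in W'$ there is a least $r_v\in\{0,1,2,3\}$ with
\begin{equation}\label{signs}
\lambda^{r_v+d(v)-\tau_j}\,(-1)^{|N(v)\cap C|}\equiv\chi_v\pmod M,
\end{equation}
where $N(v)$ is the neighborhood of $v$. Put $b_v=r_v+4kt_v$, $h=8k^2$,
$R=h(\rho+1)$ and
\[
\beta_v=\begin{cases}2h&\text{if }v\in B_j\cap C,\\
h+b_v&\text{if }v\in W',\\ 0&\text{otherwise.}\end{cases}
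\]
We extend $b$ and $\beta$ additively to sets. Then $b(W')<h$. For $0\le i<R$,
obtain $u_j^{(i)}$ from $u_j$ by joining each $v\in B_j$ to $4i\beta_v$ random
new neighbors in $U$. The algorithm gives up if there are not enough of them.

We claim that each $u_j^{(i)}$ is nearly uniform. Condition on the residues
modulo $4$ of the numbers $|N(v)\cap U|$, $v\in B_j$. This fixes $\beta$. The
numbers remain independent. Each has a unimodal law on a progression of
difference $4$, with largest atom $O(\zeta^{-1/2})$. Shifting it by $4i\beta_v$
changes this law by $O(Rh\zeta^{-1/2})$ in total variation. Given their sizes,
the neighborhoods are uniform, both before and after the change. So $u_j^{(i)}$
is within $O(\rho Rh\zeta^{-1/2})$ of uniform.

We have $h=O(n^{0.002})$, $\rho=O(n^{0.02})$ and $R=O(n^{0.022})$. The
probability that $\mathcal O_j$ fails on some $u_j^{(i)}$ is therefore
\[
O\Big(\rho R^2h\,\zeta^{-1/2}+R\sqrt{(\log m)/m}\Big)
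=O\big(n^{-0.009}+n^{-0.003}\sqrt{\log n}\big)=o(1).
\]

\paragraph{Step 5: Interpolation.}
For a $j$-local set $S$ put
\[
\eta(S)=\beta(S)-\beta(C)-h(|S|-|C|)
=b(S\cap W')-h\,|(S\triangle C)\setminus W'| .
\]
Then $-h\rho\le\eta(S)<h$. Moreover, $\eta(S)\ge0$ if and only if $S=C\cup T$
with $T\subseteq W'$. The polynomial
\[
P(X)=\sum_{S\ j\text{-local}}\lambda^{g(S)}\,\omega(G[S])\,X^{h\rho+\eta(S)}
\]
has degree less than $R$. Passing from $u_j$ to $u_j^{(i)}$ adds
$4i(\beta(S)-\beta(C))$ to $g(S)$ and does not change $G[S]$. Hence
\[
P(\lambda^{4i})=\sum_{s\le\min(K,\,|C|+\rho)}
\lambda^{4ih(\rho+|C|-s)}\,\Phi_{j,s}(u_j^{(i)}).
\]
The exponents here are nonnegative, so we know $P(\lambda^{4i})$ modulo
$\lambda^\Gamma$ for $0\le i<R$. Each denominator
$\prod_{i'\ne i}(\lambda^{4i}-\lambda^{4i'})$ in Lagrange's formula is an
$\ell$-adic unit times $\lambda^t$, with $t\le4R^2$. So we obtain the
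coefficients of $P$ modulo $\lambda^{\Gamma-4R^2}$.

For $0\le t<h$, the coefficient of $X^{h\rho+t}$ is
\[
c_t=\sum_{T\subseteq W',\ b(T)=t}\lambda^{g(C\cup T)}\,\omega(G[C\cup T]),
\]
and $0\le g(C\cup T)\le k(L+\zeta)\le2kL$. By (i) and (iii),
$\lambda_2^{2kL}c_t$ is an integer of absolute value at most
$2^{k+2k^2L+kK^2}=2^{o(\Gamma)}$. We know it modulo $\ell^{\Gamma-4R^2}$, and
hence exactly.

Now reduce modulo $M$. Since $\sum_{v\in W'}r_v<4k$, the number $b(T)$
determines both $\sum_{v\in T}r_v$ and $\sum_{v\in T}t_v$. By (iii) and
(\ref{signs}),
\[
\sum_{t=0}^{h-1}c_t\,\lambda^{t\bmod4k}X^{\lfloor t/4k\rfloor}
\equiv(-1)^{e(C)}\sum_{T\subseteq W'}(-1)^{e(T)}\prod_{v\in T}\chi_vX^{t_v}
\pmod M .
\]
By (\ref{hide}) this is $\pm2^\alpha X^\gamma N_\varphi(X)$. As $M$ is odd, the
algorithm can divide by $2^\alpha X^\gamma$. Finally, it guesses the sign.
\end{proof}

\section{Application to the three polynomials}\label{sec_poly}
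We use the following theorem of \cite{CPS}. Suppose that a randomized
polynomial time algorithm computes the permanent on an inverse polynomial
fraction of the matrices of each order, over a finite field whose size exceeds
a suitable polynomial in the order and the inverse of that fraction. Then
$\mathbf{P}^{\sP}=\mathbf{BPP}$.

\begin{proof}[Proof of Theorem \ref{thm_poly}]
On a typical graph, each of $T$ and $\xi$ determines $I$. So we may assume that
$I$ is weakly computable. If $G$ is typical and $|S|=s$, then
\begin{equation}\label{cuts}
s(n/2-n^{0.51}-s)\le\cut(S)\le s(n/2+n^{0.51}).
\end{equation}
Let $s\le K$. By (\ref{cuts}) and (T2), the terms of $I(G,t)$ whose exponent is
within $n/5$ of $sn/2$ come exactly from the sets of size $s$ and their
complements. So $I$ yields $\sum_{|S|=s}t^{\cut(S)}$.

Take $\ell=2$, $\lambda=2^k$ and $M=\lambda^2+1$. For a graph $H$ with $s$
vertices put
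\[
\omega(H)=(-1)^{\binom s2}\lambda^{s(s-1)-2|E(H)|}.
\]
Conditions (i)--(iii) hold, and $\sigma_s(G)$ is a known multiple of
$\sum_{|S|=s}\lambda^{\cut(S)}$. So Proposition \ref{prop_main} applies. The
coefficients of $N_\varphi$ lie in $[0,M)$, so we obtain them exactly. The
constant coefficient counts the zeros of $\varphi$.

Thus every function in $\sP$ can be computed, on every input, with inverse
polynomial probability. In particular this holds for the permanent of an
$r\times r$ matrix modulo any prime below $2^r$, with one polynomial in $r$ for
all these primes. The theorem of \cite{CPS} completes the proof.
\end{proof}

\section{Application to single evaluations}\label{sec_points}
Fix rationals $w$ and $Y\notin\{0,\pm1\}$, and put $\lambda=1/Y$. Define
\[
\Xi_q(G)=\sum_{D\subseteq V}w^{|D|}Z(G-D,q,Y-1)
=\sum_{D,\pi}w^{|D|}\,(q)_{|\pi|}\,Y^{e(\pi)} .
\]
Here $\pi$ runs over the partitions of $V\setminus D$, $e(\pi)$ counts the edges
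inside its blocks, and $(q)_i$ is the falling factorial. The second equality is
the usual expansion of $Z$ over colorings. Comparing with (\ref{xi}), we get
\[
\xi(G,x,y,z)=\Xi_q(G)\quad\text{for}\quad Y=1+y,\quad q=x+z/y,\quad w=-z/y .
\]
Let $\Xi'_q=(\Xi_q-w^n)/q$. This is a polynomial in $q$, so it is also defined
for $q=0$. Let $\sigma^q=(\sigma^q_0,\dots,\sigma^q_K)$ be the sums
(\ref{sigma}) with the weight
\[
\omega_q(H)=Y^{|E(H)|}\,\Xi_{q-1}(H).
\]
If $H$ has $s$ vertices, then $\omega_q(H)$ is an integer polynomial in $q,w,Y$
of degree at most $s^2$, with coefficients of size $\exp(O(s^2))$.

Let $\|\cdot\|$ be the ordinary absolute value if $|Y|>1$. Otherwise let it be
the $p'$-adic one, for a prime $p'$ dividing the denominator of $Y$. In both
cases $\|\lambda\|<1$, and an integer in $[-N,N]$ can be recovered in
polynomial time from a rational approximation with $\|\cdot\|$-error below
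$1/(2N+1)$.

\begin{lem}\label{lem_sector}
Let $q$ be rational. If $\Xi'_q$ is weakly computable, then so is $\sigma^q$.
\end{lem}
\begin{proof}
Let $G$ be typical. We have
\[
\lambda^{|E|}\,\Xi'_q(G)=\sum_{D\ne V,\ \pi}
w^{|D|}\,(q-1)_{|\pi|-1}\,\lambda^{|E|-e(\pi)} .
\]
Group the terms by the number $s$ of vertices outside a largest block. If
$s<n/2$, this block $V\setminus S$ is unique. Since
$|E|-e(V\setminus S)=d(S)-e(S)$, group $s$ sums to $\sigma_s^q(G)$ for
$s\le K$.

Group $s$ has at most $n^{2s}$ terms, with coefficients of norm $n^{O(s)}$. For
$s\le n/4$, the exponent of $\lambda$ is at least $s(n/2-n^{0.51}-s)$, by
(\ref{cuts}). For $s>n/4$, some union of blocks and vertices of $D$ has size
between $n/4$ and $3n/4$, so the exponent is at least $n^2/20$, by (T2). Hence,
for $j\le K$, the groups $s>j$ have total norm at most
$\|\lambda\|^{jn/2+n/3}$.

Suppose that $\sigma^q_0,\dots,\sigma^q_{j-1}$ are known. Then we know
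$\lambda^{-j\lfloor n/2\rfloor}\sigma_j^q$ with error $\exp(-\Omega(n))$. By
(T1), multiplication by an explicit integer of size $\exp(O(n^{0.58}))$ turns
this number into an integer of size $\exp(O(n^{0.58}))$. So we recover it
exactly.
\end{proof}

\begin{lem}\label{lem_descent}
Let $q$ be rational. If $\sigma^q$ is weakly computable, then so is
$\Xi_{q-1}$.
\end{lem}
\begin{proof}
Call $G$ \emph{$s$-separated} if its $s$-th and $(s+1)$-st smallest degrees
differ by at least $n^{0.42}$. In a typical graph, the interval
$[\tau+\sqrt n,\tau+2\sqrt n]$ contains at most $K$ degrees, so it has a gap of
length at least $\sqrt n/(K+1)$. By (T3) and (T4), the graph is $s$-separated
for some $s\in[k,K]$. So for each successful $n$ there is an $s\in[k,K]$ such
that, with probability at least $n^{-c}/2K$, the graph is $s$-separated and the
answer $\sigma^q(G)$ is right.

In this case let $W$ consist of the $s$ vertices of smallest degree. Every other
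set $S$ of size $s$ has $d(S)\ge d(W)+n^{0.42}$. Therefore
\[
\big\|\lambda^{-d(W)}\sigma_s^q(G)-\omega_q(G[W])\big\|
\le n^s\exp(O(s^2))\,\|\lambda\|^{n^{0.42}} .
\]
As $s^2\le n^{0.14}$, we recover $\omega_q(G[W])$, and so $\Xi_{q-1}(G[W])$,
exactly.

Given a random graph $H$ with $s$ vertices, guess $n<(s+1)^{1000}$, sample $G$,
replace $G[W]$ by $H$, and apply this procedure. An $s$-separated graph is
stable. So by Lemma \ref{lem_replace} we obtain $\Xi_{q-1}(H)$ with probability
$s^{-O(1)}$. Finally, a successful $n\in[N^{1000},N^{1000c}]$ gives an
$s\in[N,N^{1000c}]$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_tutte} and \ref{thm_xi}]
In Theorem \ref{thm_xi} we have $q\ne0$, so $\Xi'_q$ is weakly computable. Both
(a) and (b) imply that $y$ and $Y$ are units modulo $p$. Hence $p$ does not
divide the denominators of $q$ and $w$.

In Theorem \ref{thm_tutte} take $Y=b$, $w=0$ and $q=(a-1)(b-1)\ne1$. Then
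$\Xi'_q$ is weakly computable by (\ref{tutte}). The number $b^2+1\ge5$ is not
divisible by $4$, so it has an odd prime divisor $p$, and we are in case (b).

Let $t\ge0$ be least such that $q'=q-t$ is congruent modulo $p$ to $1$ in case
(a), and to $2$ in case (b). None of $q-1,\dots,q-t$ is zero. Indeed, if $q$ is
a positive integer, then $q'\ge1$ in case (a) and $q'\ge2$ in case (b).
Applying Lemmas \ref{lem_sector} and \ref{lem_descent} alternately, we find
that $\sigma^{q'}$ is weakly computable.

Let $H$ have $s$ vertices. Modulo $p$, we have $\Xi_{q'-1}(H)\equiv w^s$ in case
(a), and $\Xi_{q'-1}(H)\equiv Y^{|E(H)|}$ in case (b). In both cases
$\mu^s\omega_{q'}(H)\equiv(-1)^{|E(H)|}$ for a suitable integer $\mu$. Let
$N\equiv1\pmod p$ be a common denominator of $q',w,Y$. Then
$\omega(H)=N^{s^2}\mu^s\omega_{q'}(H)$ satisfies (iii) with $M=p$, and $\lambda$
satisfies (ii).

If the numerator of $\lambda$ has a prime divisor $\ell$, then (i) holds too.
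Otherwise we pass to complements. We have
\[
\sigma_s(\overline G)=\lambda^{s(n-1)}\sum_{|S|=s}\lambda^{-d(S)}\,
\omega\big(\overline{G[S]}\big),
\]
and $\overline G$ is again a random graph. So we may replace $\lambda$ by
$1/\lambda$ and $\omega(H)$ by $(-1)^{\binom s2}\omega(\overline H)$, after
which (i)--(iii) hold. By Proposition \ref{prop_main}, we can compute every
$N_\varphi$ modulo $p$ with inverse polynomial probability.

L. Valiant and V. Vazirani \cite{VV} showed that adding random constraints to a
satisfiable circuit leaves exactly one satisfying assignment with inverse
polynomial probability. So it suffices to find the zero $u^*\in\{0,1\}^r$ of a
quadratic $\varphi_0\ge0$ which has exactly one zero. With new variables
$v_1,\dots,v_r$ put
\[
\varphi=(r+1)\Big(\varphi_0(u)+\big(1-\sum_iv_i\big)^2+\sum_iv_i(1-u_i)\Big)
+\sum_i i\,v_i .
\]
For $1\le i\le r$, the coefficient of $X^{2i}$ in $N_\varphi$ is $u_i^*$. So we
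find $u^*$ with inverse polynomial probability. We can check each candidate
and repeat, and hence $\mathbf{NP}=\mathbf{RP}$.
\end{proof}

\section{Open questions}\label{sec_open}
\paragraph{Chromatic and matching polynomials:}
Our method needs an edge weight $Y$ whose powers have different sizes. It says
nothing about the chromatic polynomial, where $Y=0$, or about the matching
polynomial and the number of forests, where $Y=1$.
\begin{question}
Are these three invariants $\sP$-hard on a uniformly random graph?
\end{question}

\paragraph{A dichotomy for random graphs:}
For a single evaluation we compute modulo one prime. This is the source of the
congruences in Theorem \ref{thm_xi}. It is also the reason why we conclude only
that $\mathbf{NP}=\mathbf{RP}$.
\begin{question}
Let $x,y,z$ be rational, with $y\notin\{0,-1,-2\}$, $xy+z\ne0$ and
$(x,z)\ne(1,0)$. Does weak computability of $\xi(G,x,y,z)$ always imply
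$\mathbf{P}^{\sP}=\mathbf{BPP}$?
\end{question}

\small
\begin{thebibliography}{99}
\bibitem{AA} S. Aaronson and A. Arkhipov, The computational complexity of
linear optics, \emph{Theory of Computing} 9 (2013).
\bibitem{AFW} N. Alon, A. Frieze and D. Welsh, Polynomial time randomized
approximation schemes for Tutte--Gr\"othendieck invariants: the dense case,
\emph{Random Structures Algorithms} 6 (1995).
\bibitem{Asc} R. Ascoli, B. Frederickson, S. Frederickson, C. McFarland and
L. Post, Almost all graphs are vertex-minor universal, arXiv:2602.09049.
\bibitem{AGM} I. Averbouch, B. Godlin and J.A. Makowsky, A most general edge
elimination graph polynomial, arXiv:0712.3112.
\bibitem{BES} L. Babai, P. Erd\H{o}s and S.M. Selkow, Random graph
isomorphism, \emph{SIAM J. Comput.} 9 (1980).
\bibitem{BBB} E. Boix-Adser\`a, M. Brennan and G. Bresler, The average-case
complexity of counting cliques in Erd\H{o}s--R\'enyi hypergraphs,
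arXiv:1903.08247.
\bibitem{CPS} J.-Y. Cai, A. Pavan and D. Sivakumar, On the hardness of
permanent, \emph{Proc. STACS} 1999.
\bibitem{Cau} M. Cautr\`es, N. Claudet, M. Mhalla, S. Perdrix, V. Savin and
S. Thomass\'e, Vertex-minor universal graphs for generating entangled quantum
subsystems, arXiv:2402.06260.
\bibitem{GK} D. Gamarnik and E.C. K{\i}z{\i}lda\u{g}, Computing the partition
function of the Sherrington--Kirkpatrick model is hard on average,
arXiv:1810.05907.
\bibitem{GR} O. Goldreich and G. Rothblum, Counting $t$-cliques: worst-case to
average-case reductions and direct interactive proof systems,
\emph{Proc. FOCS} 2018.
\bibitem{Hof} C. Hoffmann, A most general edge elimination polynomial --
thickening of edges, \emph{Fund. Inform.} 98 (2010).
\bibitem{IJKW} R. Impagliazzo, R. Jaiswal, V. Kabanets and A. Wigderson,
Uniform direct product theorems: simplified, optimized, and derandomized,
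\emph{SIAM J. Comput.} 39 (2010).
\bibitem{ILL} R. Impagliazzo, L. Levin and M. Luby, Pseudo-random generation
from one-way functions, \emph{Proc. STOC} 1989.
\bibitem{JVW} F. Jaeger, D.L. Vertigan and D.J.A. Welsh, On the computational
complexity of the Jones and Tutte polynomials, \emph{Math. Proc. Cambridge
Philos. Soc.} 108 (1990).
\bibitem{Lip} R. Lipton, New directions in testing, in \emph{Distributed
Computing and Cryptography}, AMS, 1991.
\bibitem{Mar} K. Markstr\"om, From the Ising and Potts models to the general
graph homomorphism polynomial, arXiv:1401.6335.
\bibitem{Tri} M. Trinks, The covered components polynomial: a new
representation of the edge elimination polynomial, \emph{Electron. J. Combin.}
19 (2012).
\bibitem{VV} L.G. Valiant and V.V. Vazirani, NP is as easy as detecting unique
solutions, \emph{Theoret. Comput. Sci.} 47 (1986).
\end{thebibliography}
\end{document}
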